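\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title[Scaling limits for random transpositions]{Critical and supercritical scaling limits
for the cycles of the random transposition walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The random transposition walk on $n$ points has a phase transition at time $t=1/n$. For fixed
$nt>1$, Schramm proved that the long cycles obey the Poisson--Dirichlet law. We determine how this
law emerges. The Schur averages of a biorthogonal ensemble of Stieltjes--Wigert type show that, for all
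$n$ and $t$, the walk is exactly a uniform permutation within the blocks of a random partition.
The block sizes have an explicit determinantal description. In the window $nt=1+\lambda n^{-1/3}$ we
prove that the cycle lengths, divided by $n^{2/3}$, converge to a coagulation--fragmentation process,
as proposed by Berestycki and Durrett, and we evaluate all its fixed time correlation functions.
We also prove the Poisson--Dirichlet law down to the sharp threshold $n^{1/3}(nt-1)\to\infty$.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}
A classical limit law of combinatorial probability concerns a uniform random permutation of $n$
points. Its ordered cycle lengths, divided by $n$, converge in law in $\ell^1$ to the
Poisson--Dirichlet distribution PD(1). This has the correlation functions
\begin{equation}\label{PD}
\rho_{(r)}^{(PD)}(x_1,\dots,x_r)=\frac{\chi_{x_1+\cdots+x_r<1}}{x_1\cdots x_r},\qquad x_a>0,
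\end{equation}
where $\chi$ denotes an indicator; see \cite{ABT03}.

The same law governs a permutation which is far from uniform. Start from the identity in $S_n$, and
multiply on the left by each transposition at the times of an independent rate one Poisson process.
Write $\pi_t$ for the result at time $t$, and $L_1\ge L_2\ge\cdots$ for its cycle lengths.
The diagonalisation of Diaconis and Shahshahani \cite{DS81} gives
\begin{equation}\label{DS}
\PP(\pi_t=\sigma)=\frac{e^{-t\binom n2}}{n!}\sum_{\kappa\vdash n}d_\kappa\,\chi^\kappa(\sigma)\,
e^{tc(\kappa)},\qquad c(\kappa)=\frac12\sum_j\kappa_j(\kappa_j-2j+1),
\end{equation}
with $\chi^\kappa$ the irreducible character labelled by $\kappa$, and $d_\kappa$ its dimension. Set
\begin{equation}\label{eps}
nt=1+\varepsilon,\qquad \varepsilon=\lambda n^{-1/3},\qquad \nu=n^{2/3}.
\end{equation}
The transpositions used up to time $t$ form an Erd\H os--R\'enyi graph. For $\varepsilon>0$ fixed,
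it has a giant component of size close to $\zeta n$, where
\begin{equation}\label{zeta}
1-\zeta=e^{-(1+\varepsilon)\zeta},\qquad 0<\zeta<1.
\end{equation}
Aldous conjectured (see \cite{BD06}) that at supercritical times the cycles divide this component
according to PD(1). Schramm \cite{Sc05} proved this for $\varepsilon$ bounded away from zero.
Further proofs that macroscopic cycles appear were given by Berestycki \cite{Be11}, and by Berestycki
and Kozma \cite{BK15}. The latter computed, for all $n$ and $t$, the mean number of cycles of each length.

For the graph, the passage through the transition is well understood. With $\lambda$ fixed the
components are of order $\nu$ and evolve as the multiplicative coalescent \cite{Al97}, and the giant
is present once $\lambda\to\infty$ \cite{Lu90}. The corresponding problems for the permutation are our
subject. The first is to find the scaling limit of the cycles for $\lambda$ fixed. Berestycki and
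Durrett \cite{BD06} proposed that it is a coagulation--fragmentation process, out of which PD(1) should
grow, and the critical window is again listed as a problem in \cite{AKM21}. The second is to prove
Aldous' conjecture in the remaining supercritical range $n^{-1/3}\ll\varepsilon\ll1$. We know of no
written solution of either. (We do recall that work in progress on the window, by random graph methods,
was announced in talks by C.~Goldschmidt and D.~Yeo.)

Our method comes from Forrester's study of the Stieltjes--Wigert ensemble \cite{Fo20}. There the
average of a Schur polynomial in exponential variables is evaluated as a Gaussian in the parts of the
partition times a product over pairs. The moments then follow by expanding a power sum in Schur
polynomials. The coefficient $d_\kappa e^{tc(\kappa)}$ in \eqref{DS} has this same form. We will see that it
is a limiting Schur average for the probability density function (PDF) on $\mathbb R^N$
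\begin{equation}\label{pdf}
p_N(x_1,\dots,x_N)\propto\prod_{l=1}^Ne^{-x_l^2/2t}\prod_{1\le j<l\le N}(x_j-x_l)\sinh\frac{x_j-x_l}2 .
\end{equation}
With $u_j=N^{-1}e^{x_j-Nt/2}$ and $f$ a symmetric function, let $\langle f\rangle_N$ be the average of
$f(u_1,\dots,u_N)$ with respect to \eqref{pdf}. Put $\langle f\rangle=\lim_{N\to\infty}\langle f\rangle_N$,
with $t$ held fixed. The power sum of degree $n$ is the monomial symmetric function $m_{(n)}$.
When the calculation is extended to every monomial symmetric function $m_\mu$, the averages turn out to be
probabilities.

\begin{proposition}\label{P1}
For all $n\ge1$ and $t>0$, the numbers
\begin{equation}\label{Pmu}
P_t(\mu)=n!\,e^{-t\binom n2}\langle m_\mu\rangle,\qquad\mu\vdash n,
\end{equation}
form a probability distribution. Choose $(B_1\ge B_2\ge\cdots)$ from it, divide $\{1,\dots,n\}$ uniformly at
random into blocks of these sizes, and permute each block uniformly and independently. The resulting
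permutation has the law of $\pi_t$.
\end{proposition}

Let $G_n(k_1,\dots,k_m)$ be the expected number of $m$-tuples of distinct indices $(j_1,\dots,j_m)$
such that $B_{j_a}\ge k_a$ for each $a$. In Section \ref{S3} we prove Proposition \ref{P1} and
evaluate these moments.

\begin{proposition}\label{P2}
Let $k_1,\dots,k_m\ge2$ be integers with sum $K\le n$. Put $M=n-K$ and
$(z)_k=z(z+1)\cdots(z+k-1)$. Then
\begin{equation}\label{G}
G_n(k_1,\dots,k_m)=W\int\det\Big[\frac1{z_a+k_a-z_b}\Big]_{a,b=1}^m
\prod_{a=1}^mf_{k_a}(z_a)\,\frac{z_a+k_a-M}{z_a-M}\,\frac{dz_a}{2\pi i},
\end{equation}
where all variables run upwards along one line ${\rm Re}\,z=c>M$, and
$$
W=\frac{n!}{M!}\,e^{-tK(n+M-1)/2},\qquad f_k(z)=\frac{e^{tk(z+(k-1)/2)}}{(z+1)_k}.
$$
\end{proposition}

This formula is well suited to the critical window, which is treated in Section \ref{S4.1}. For
$x_1,\dots,x_m>0$ put $s=\lambda-\sum_ax_a$. With all variables on one line ${\rm Re}\,w=c_0>s$, define
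\begin{multline}\label{cG}
\cG_\lambda(x_1,\dots,x_m)=e^{(s^3-\lambda^3)/6}\int\det\Big[\frac1{w_a+x_a-w_b}\Big]_{a,b=1}^m\\
\times\prod_{a=1}^me^{((w_a+x_a)^3-w_a^3)/6}\,\frac{w_a+x_a-s}{w_a-s}\,\frac{dw_a}{2\pi i}.
\end{multline}

\begin{proposition}\label{P3}
Let $n^{1/3}(nt-1)\to\lambda\in\mathbb R$. Then $(B_j/\nu)_{j\ge1}$ converges in law in $\ell^2$ to a
sequence $b_1\ge b_2\ge\cdots$, whose law is uniquely determined by
\begin{equation}\label{bmom}
\EE\sum_{j_1,\dots,j_m\ {\rm distinct}}\ \prod_{a=1}^m\chi_{b_{j_a}\ge x_a}=\cG_\lambda(x_1,\dots,x_m),
\qquad m\ge1.
\end{equation}
Furthermore $(L_j/\nu)_{j\ge1}$ converges in law in $\ell^2$. The limit $Y(\lambda)$ is obtained by
breaking each $b_j$ in proportions given by an independent PD(1) sequence, and ordering all the pieces.
\end{proposition}

\begin{corollary}\label{C1}
The correlation functions of $Y(\lambda)$ are
\begin{equation}\label{rho}
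\rho_{(r)}(x_1,\dots,x_r)=\frac1{x_1\cdots x_r}\sum_{\{A_1,\dots,A_m\}}
\cG_\lambda\Big(\sum_{a\in A_1}x_a,\dots,\sum_{a\in A_m}x_a\Big),
\end{equation}
where the sum is over the set partitions of $\{1,\dots,r\}$. For the longest cycle,
\begin{equation}\label{tail}
\PP(Y_1(\lambda)>x)\mathop{\sim}_{x\to\infty}\frac8{\sqrt{2\pi}}\,x^{-9/2}e^{-x(x-2\lambda)^2/8}.
\end{equation}
\end{corollary}

The cases $m=1,2$ of \eqref{G} are enough to solve the second problem, as we show in Section
\ref{S4.2}. The conclusion reaches cycles much shorter than $\zeta n$, and so strengthens that of
\cite{Sc05} for fixed $\varepsilon$ as well.

\begin{proposition}\label{P4}
Let $0<\varepsilon\le\varepsilon_0$ and $\varepsilon^3n\to\infty$. With probability tending to one,
\begin{equation}\label{B2}
B_2\le16(1+\varepsilon_0)\,\varepsilon^{-2}\log(\varepsilon^3n),
\end{equation}
so that all longer cycles are cycles of a uniform permutation of $B_1$ points. Also,
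$(B_1-\zeta n)/\sigma_n$ converges in law to a standard normal variable, where
$$
\sigma_n^2=\frac{n\zeta(1-\zeta)}{(1-(1+\varepsilon)(1-\zeta))^2}.
$$
In particular $(L_j/(\zeta n))_{j\ge1}$ converges to PD(1) in finite dimensional distributions.
\end{proposition}

It remains to let $\lambda$ vary. By the split--merge chain we mean the Markov chain on finite
collections of masses in which each pair $x,x'$ merges at rate $xx'$, and each mass $x$ splits at
rate $x^2/2$ at a uniformly chosen point. The following result, proved in the Appendix, is the
statement proposed in \cite{BD06}.

\begin{proposition}\label{P5}
With $t$ given by \eqref{eps}, the $\ell^2$-valued process $\lambda\mapsto(L_j/\nu)_{j\ge1}$ converges in
finite dimensional distributions to a Markov process $(Y(\lambda))_{\lambda\in\mathbb R}$. Its transition
kernel $P_\tau(x,\cdot)$ is the weak limit, as $m\to\infty$, of the law at time $\tau$ of the split--merge
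chain started from $(x_1,\dots,x_m)$. As $\lambda\to\infty$, $Y(\lambda)/(2\lambda)$ converges to PD(1) in
finite dimensional distributions.
\end{proposition}

\section{Interpretations of the PDF (\ref{pdf})}\label{S2}
\subsection{A classical gas}
Read as a Boltzmann factor at $\beta=2$, \eqref{pdf} describes harmonically confined particles. Their pair
potential is the mean of $-\log|x-x'|$, which belongs to the Gaussian unitary ensemble (GUE), and
$-\log|\sinh((x-x')/2)|$, which belongs to the Stieltjes--Wigert ensemble \cite{Fo20}. Each pair factor in
\eqref{pdf} is non-negative, and this is the source of the positivity in Proposition \ref{P1}.

\subsection{Non-intersecting walkers, and the GUE with a source}\label{S2.2}
Write $\Delta(\xi)=\prod_{j<l}(\xi_j-\xi_l)$. For $y\in\mathbb R^N$ introduce the signed measure
$$
\omega_y(d\xi)=\frac{\Delta(\xi)\det[e^{y_j\xi_l}]_{j,l=1}^N}{N!\,(2\pi t)^{N/2}t^{N(N-1)/2}}
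\prod_{l=1}^Ne^{-\xi_l^2/2t}\,d\xi_l .
$$
The integral $\int\xi^re^{y\xi-\xi^2/2t}d\xi$ equals $\sqrt{2\pi t}\,e^{ty^2/2}$ times a monic polynomial of
degree $r$ in $ty$. The Andr\'eief and Vandermonde identities therefore give the total mass
\begin{equation}\label{Z}
Z(y):=\int\omega_y(d\xi)=\Delta(y)\,e^{t\sum_jy_j^2/2}.
\end{equation}
For distinct $y_j$, the measure $\omega_y/Z(y)$ is the law at time $t$ of non-intersecting Brownian
walkers started at the origin with drifts $y_j$. It is also the eigenvalue law of a GUE matrix with a source.

For a partition $\kappa$ with at most $N$ parts, put $y_j^\kappa=\kappa_j-j+\frac12$. The Vandermonde
identity gives
$$
\det[e^{y_j^\emptyset\xi_l}]_{j,l=1}^N=\prod_le^{-N\xi_l/2}\prod_{j<l}2\sinh\frac{\xi_j-\xi_l}2 .
$$
Hence, in the variables $\xi_l=x_l-Nt/2$, the PDF \eqref{pdf} is $\omega_{y^\emptyset}/Z(y^\emptyset)$, and
$u_l=e^{\xi_l}/N$. This equally spaced case is studied in \cite{CW14}. It also gives the logarithms of
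the squared singular values of Brownian motion on ${\rm GL}_N(\mathbb C)$ \cite{JO06}, and our limit
$N\to\infty$ is then the edge limit considered in \cite{Ah23}.

\section{Proof of Proposition \ref{P1} and its consequences}\label{S3}
\subsection{A Schur function average}
We follow the derivation of the Stieltjes--Wigert average in \cite[\S3.1]{Fo20}; that average is
originally due to Dolivet and Tierz \cite{DT07}. Facts about symmetric functions are taken from \cite{Ma95}.

\begin{proposition}\label{PS}
For every partition $\kappa$,
\begin{equation}\label{Schur}
\langle s_\kappa\rangle=\frac{d_\kappa}{|\kappa|!}\,e^{tc(\kappa)}.
\end{equation}
\end{proposition}

\begin{proof}
The expression for $s_\kappa$ as a ratio of determinants says that
\begin{equation}\label{tilt}
s_\kappa(e^{\xi_1},\dots,e^{\xi_N})\,\omega_{y^\emptyset}=\omega_{y^\kappa}.
\end{equation}
Now $\sum_j((y_j^\kappa)^2-(y_j^\emptyset)^2)=2c(\kappa)$ and
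$\Delta(y^\kappa)/\Delta(y^\emptyset)=s_\kappa(1^N)$. By \eqref{Z} and the hook content formula,
$$
\langle s_\kappa\rangle_N=N^{-|\kappa|}\frac{Z(y^\kappa)}{Z(y^\emptyset)}
=e^{tc(\kappa)}\frac{d_\kappa}{|\kappa|!}\prod_{(i,j)\in\kappa}\Big(1+\frac{j-i}N\Big).
$$
Let $N\to\infty$.
\end{proof}

Since the Schur functions are a basis, $\langle f\rangle$ exists for every symmetric function $f$. We
will use the augmented monomials
$$
\tilde m_{k_1,\dots,k_m}=\sum_{j_1,\dots,j_m\ {\rm distinct}}u_{j_1}^{k_1}\cdots u_{j_m}^{k_m}.
$$

\begin{proof}[Proof of Proposition \ref{P1}]
For $\sigma\in S_n$, let $p_\sigma$ be the product over the cycles $\gamma$ of $\sigma$ of the power sums
$\sum_ju_j^{|\gamma|}$. The Frobenius formula reads
$p_\sigma=\sum_{\kappa\vdash n}\chi^\kappa(\sigma)s_\kappa$. Comparing \eqref{Schur} with \eqref{DS} gives
\begin{equation}\label{key}
\PP(\pi_t=\sigma)=e^{-t\binom n2}\langle p_\sigma\rangle .
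\end{equation}
Multiplying out, $p_\sigma$ is the sum of $\prod_{i=1}^nu_{g(i)}$ over all maps
$g:\{1,\dots,n\}\to\{1,\dots,N\}$ which are constant on the cycles of $\sigma$. Group these maps by their
partition $\Pi$ into level sets. Let $S_\Pi$ be the group of permutations preserving each block of
$\Pi$, and let $\tilde m_\Pi$ be the augmented monomial indexed by the block sizes. Then \eqref{key} becomes
$$
\PP(\pi_t=\sigma)=\sum_\Pi Q(\Pi)\,\frac{\chi_{\sigma\in S_\Pi}}{|S_\Pi|},\qquad
Q(\Pi)=e^{-t\binom n2}|S_\Pi|\,\langle\tilde m_\Pi\rangle .
$$
We have $Q\ge0$ because the $u_j$ are positive, and summing over $\sigma$ shows that $\sum_\Pi Q(\Pi)=1$.
Finally, $Q(\Pi)$ depends only on the block sizes $\mu$. Let ${\rm Aut}(\mu)$ be the product of the
factorials of the multiplicities of the parts of $\mu$. There are $n!/(|S_\Pi|\,{\rm Aut}(\mu))$ set
partitions with sizes $\mu$, and $\tilde m_\Pi={\rm Aut}(\mu)\,m_\mu$. This gives \eqref{Pmu}.
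\end{proof}

\begin{remark}
1.~For $\mu=(n)$, the hook expansion $m_{(n)}=\sum_r(-1)^rs_{(n-r,1^r)}$ used in \cite{Fo20} turns
\eqref{Schur} into a binomial sum. The result is $P_t((n))=(1-e^{-nt})^{n-1}$, in agreement with the known
probability that $\pi_t$ is an $n$-cycle \cite{AK13}. An $n$-cycle can only come from a single block, so
$$
\max_\sigma\big(1-n!\,\PP(\pi_t=\sigma)\big)=1-(1-e^{-nt})^{n-1}.
$$
This is the exact separation distance. Its limit profile is found in \cite{FN26}, with the help of
White's strong stationary time \cite{Wh19}, which also involves an auxiliary set partition.\\
2.~Relations between products of transpositions and matrix averages are well known; see
\cite{Ok00,Le08,BEMS11}. What we exploit in \eqref{key} is that the measure and the $u_j$ are positive.
The grouping by level sets is the passage from cycles to occupation numbers familiar from the
ideal Bose gas; compare \cite{BU11}.
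\end{remark}

\subsection{Moments of the block counts}
To average a general $\tilde m_{k_1,\dots,k_m}$ we use a contour integral. Formulas of this kind, with a
Cauchy determinant, come from the theory of Macdonald processes \cite{BC14,BG16}, and a nested contour
version for \eqref{pdf} is given in \cite{Ah23}. We prove the form needed here.

For $c\in\mathbb R$ and $R\ge0$, let $\cC$ be the upward contour $\{c-(|v|-R)_++iv:v\in\mathbb R\}$. Put
$\varphi_y(z)=e^{tz^2/2}\prod_{j=1}^N(z-y_j)$.

\begin{proposition}\label{PC}
For $y\in\mathbb R^N$, positive integers $k_1,\dots,k_m$, and $c>\max_jy_j$,
\begin{equation}\label{Cauchy}
\int\tilde m_{k_1,\dots,k_m}(e^\xi)\,\omega_y(d\xi)=Z(y)\int_{\cC^m}\det\Big[\frac1{z_a+k_a-z_b}\Big]_{a,b=1}^m
\prod_{a=1}^m\frac{\varphi_y(z_a+k_a)}{\varphi_y(z_a)}\frac{dz_a}{2\pi i}.
\end{equation}
\end{proposition}

\begin{proof}
On $\cC$ we have $|z_a+k_a-z_b|\ge k_a/\sqrt2$, and the ratios of $\varphi_y$ decay exponentially. The
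integral does not depend on $c$ or $R$, because they can be changed in small steps, one variable at a
time, without meeting a pole. We may therefore take $c$ as large as we wish. Both sides vanish if two of the
$y_j$ coincide, so suppose they are distinct.

We use induction on $m$, the case $m=0$ being \eqref{Z}. Adjoin an exponent $k_0$. On the left use
$$
\tilde m_{k_0,k_1,\dots,k_m}=\tilde m_{k_0}\tilde m_{k_1,\dots,k_m}-\sum_{a=1}^m\tilde m_{k_1,\dots,k_a+k_0,\dots,k_m},
\qquad \tilde m_{k_0}(e^\xi)\,\omega_y=\sum_{j=1}^N\omega_{y+k_0e_j},
$$
where $e_j$ is the $j$th unit vector. On the right evaluate the $z_0$ integral by residues. The poles to the
left of $\cC$ are $z_0=y_j$ and $z_0=z_a-k_0$. We check that they give these two groups of terms.

By Cauchy's formula, the determinant of size $m+1$ is that of size $m$ multiplied by
$$
\frac1{k_0}\prod_{a=1}^m\frac{(z_a-z_0)(z_a+k_a-z_0-k_0)}{(z_a-z_0-k_0)(z_a+k_a-z_0)}.
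$$
At $z_0=y_j$ the product replaces $\varphi_y$ by $\varphi_{y+k_0e_j}$ in the other factors. The remaining
constant is $\varphi_y(y_j+k_0)/(k_0\varphi_y'(y_j))=Z(y+k_0e_j)/Z(y)$. This residue is thus the right side of
\eqref{Cauchy} for $y+k_0e_j$.

At $z_0=z_a-k_0$ only the entry $(0,a)$ of the determinant is singular, and it has residue one. Its
cofactor is minus the determinant of size $m$ with $(z_a,k_a)$ replaced by $(z_0,k_a+k_0)$. The ratios
with labels $0$ and $a$ combine to $\varphi_y(z_0+k_a+k_0)/\varphi_y(z_0)$. The variable $z_0$ now runs
over $\cC-k_0$, and for $c$ large this contour can be moved to $\cC$ without meeting a pole. We obtain
minus the right side of \eqref{Cauchy} with $k_a$ replaced by $k_a+k_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
The Schur function $s_{(M)}$ is the sum of all monomials of degree $M$. Hence, for $\mu\vdash n$, the
coefficient of $m_\mu$ in $\tilde m_{k_1,\dots,k_m}s_{(M)}$ counts the tuples of distinct indices
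with $\mu_{j_a}\ge k_a$ for each $a$. By \eqref{Pmu},
$$
G_n(k_1,\dots,k_m)=n!\,e^{-t\binom n2}\langle\tilde m_{k_1,\dots,k_m}s_{(M)}\rangle .
$$
By \eqref{Schur}, $n!\,e^{-t\binom n2}\langle s_{(M)}\rangle=W$. With $y=y^{(M)}$, \eqref{tilt} then gives
$$
G_n(k_1,\dots,k_m)=W\lim_{N\to\infty}\frac{N^{-K}}{Z(y)}\int\tilde m_{k_1,\dots,k_m}(e^\xi)\,\omega_y(d\xi).
$$
Apply \eqref{Cauchy}. For this $y$ the product telescopes, so that
$$
N^{-k}\frac{\varphi_y(z+k)}{\varphi_y(z)}=\frac{e^{tk(z+k/2)}}{(z+\frac32)_k}\,
\frac{z+k-M+\frac12}{z-M+\frac12}\,\frac{(z+N+\frac12)_k}{N^k}.
$$
The last factor tends to one and is bounded by $(|z|+k+1)^k$, so the limit can be taken under the integral.
Replacing each $z_a$ by $z_a-\frac12$ gives the integrand of \eqref{G}. Since $k_a\ge2$, we have
$f_{k_a}(z)=O(|z|^{-2})$ on the contours, uniformly in $R$. Letting $R\to\infty$ makes them vertical.
\end{proof}

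\begin{corollary}\label{C2}
Let $X_k$ be binomial with parameters $n$ and $1-e^{-tk}$. For $2\le k\le n$,
\begin{equation}\label{G1}
G_n(k)=\PP(X_k\ge k)+\frac{\PP(X_k=k)}{e^{tk}-1}.
\end{equation}
\end{corollary}

\begin{proof}
For $m=1$, \eqref{G} reads
$$
G_n(k)=\frac{n!}{M!}e^{-tkM}\int\frac{e^{tkz}}{(z+1)_k}\Big(\frac1k+\frac1{z-M}\Big)\frac{dz}{2\pi i}.
$$
Now $1/(z+1)_k$ is the Laplace transform of $\psi(v)=e^{-v}(1-e^{-v})^{k-1}/(k-1)!$. The term $1/k$ thus
gives the second term of \eqref{G1}. The other gives $\frac{n!}{M!}\int_0^{tk}e^{-Mv}\psi(v)\,dv$. This is the
probability that the $k$th smallest of $n$ standard exponential variables is at most $tk$, which is
$\PP(X_k\ge k)$.
\end{proof}

\begin{remark}
A block of size at least $k$ contains on average $1/k$ cycles of length $k$. So $G_n(k)/k$ is the mean number
of $k$-cycles, and \eqref{G1} is equivalent to the formula of Berestycki and Kozma \cite{BK15}.
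\end{remark}

\section{Scaling limits}\label{S4}
We will need two standard binomial estimates. Let $\mu_k=\EE X_k$, let $I_k=(\mu_k-k)_+^2/(2\mu_k)$, and fix
$\gamma<1$. Chernoff's bound and Stirling's formula give, for $1\le k\le\gamma n$,
\begin{equation}\label{bin}
\PP(X_k\le k)\le e^{-I_k},\qquad\PP(X_k=k)\le Ck^{-1/2}e^{-I_k}.
\end{equation}
Here and below, $C$ denotes a constant independent of $n$ and $k$.

\subsection{The critical window}\label{S4.1}
\begin{proposition}\label{PL}
If $n^{1/3}(nt-1)\to\lambda$ and $k_a/\nu\to x_a>0$, then
$G_n(k_1,\dots,k_m)\to\cG_\lambda(x_1,\dots,x_m)$.
\end{proposition}

\begin{proof}
In \eqref{G} put $z_a=1/t+\nu w_a$. Since $(M-1/t)/\nu\to s$, for large $n$ we may take
${\rm Re}\,w_a=c_0$ for any fixed $c_0>s$. With $\eta_j=t(\nu w+j)$ and $\eta_j'=t(n-j)-1$, we have exactly
$$
f_k(z)=(te^{1-t})^k\prod_{j=1}^k\frac{e^{\eta_j}}{1+\eta_j},\qquad
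W=(te^{1-t})^{-K}\prod_{j=0}^{K-1}\frac{1+\eta'_j}{e^{\eta'_j}}.
$$
The powers of $te^{1-t}$ cancel in \eqref{G}. For fixed $w$, the $\eta_j$ and $\eta_j'$ are $O(n^{-1/3})$.
Also $t^2\nu^3\to1$, and $\eta-\log(1+\eta)=\eta^2/2+O(|\eta|^3)$. So if $k/\nu\to x$, the logarithms of the two
products tend to
$$
\frac12\int_0^x(w+v)^2dv=\frac{(w+x)^3-w^3}6,\qquad
-\frac12\int_0^{\lambda-s}(\lambda-v)^2dv=\frac{s^3-\lambda^3}6 .
$$
The Jacobian $\nu^m$ is absorbed by the determinant, and the integrand converges pointwise to that of
\eqref{cG}.

The scaled entries of the determinant are bounded, and so are the factors $(z_a+k_a-M)/(z_a-M)$. Moreover, if
$c>0$, $c+k\le2n$ and $k\ge2$, then
\begin{equation}\label{dom}
\frac{|f_k(c+iv)|}{f_k(c)}=\prod_{j=1}^k\Big(1+\frac{v^2}{(c+j)^2}\Big)^{-1/2}
\le\Big(1+\frac{kv^2}{8n^2}\Big)^{-1}.
\end{equation}
Here $v=\nu\,{\rm Im}\,w$ and $k\nu^2/n^2\to x$, so dominated convergence applies.
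\end{proof}

For $m=1$ the limit can also be read off from \eqref{G1} by the de Moivre--Laplace theorem. With $\Phi$ the
standard normal distribution function,
\begin{equation}\label{cG1}
\cG_\lambda(x)=\Phi(\alpha)+x^{-3/2}\Phi'(\alpha),\qquad\alpha=\sqrt x\,(\lambda-x/2).
\end{equation}
For $m$ equal arguments with $mx\ge\lambda+3x/2$, we may take $w_a=-x/2+iv_a$ in \eqref{cG}. Each exponential in
the product is then $e^{x^3/24-xv_a^2/2}$, and each rational factor has modulus at most $2$. Hadamard's
inequality bounds the determinant by $m^{m/2}x^{-m}$. Thus
\begin{equation}\label{Had}
\cG_\lambda(x,\dots,x)\le m^{m/2}\Big(\frac{2e^{x^3/24}}{\sqrt{2\pi x^3}}\Big)^me^{((\lambda-mx)^3-\lambda^3)/6}.
\end{equation}

\subsubsection{Proof of Proposition \ref{P3}}
Let $\mathcal N_n(x)$ be the number of blocks of size at least $x\nu$. A mixed moment
$\EE\prod_a\mathcal N_n(x_a)$ is a finite sum of values of $G_n$, as is seen by grouping together equal
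block indices. It therefore converges, by Proposition \ref{PL}. By \eqref{Had}, the limiting factorial
moments of $\mathcal N_n(x)$ are bounded in $m$, so the limiting moment problem is determinate. Hence
the $\mathcal N_n(x)$ converge jointly in law, for any finite set of $x>0$.

Now $B_j\ge x\nu$ exactly when $\mathcal N_n(x)\ge j$. Also $B_1/\nu$ is tight, because $\cG_\lambda(x)\to0$ as
$x\to\infty$. So $(B_j/\nu)$ converges in finite dimensional distributions to a sequence $(b_j)$. Since
\eqref{cG1} is continuous, no $b_j$ has an atom in $(0,\infty)$. The limit of $\mathcal N_n(x)$ is therefore
$\#\{j:b_j\ge x\}$. This proves \eqref{bmom}, and that \eqref{bmom} determines the law.

For convergence in $\ell^2$, note from \eqref{G1} and \eqref{bin} that $G_n(k)\le1+Cnk^{-3/2}$ for
$k\le n/2$; the case $k=1$ is trivial. For $0<\delta<1$ it follows that
$$
\limsup_{n\to\infty}\EE\sum_j\min(B_j/\nu,\delta)^2\le\limsup_{n\to\infty}\frac1{\nu^2}
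\sum_{k\le\lceil\delta\nu\rceil}2k\,G_n(k)\le C\sqrt\delta .
$$
As $\mathcal N_n(\delta)$ is tight, $\sum_{j>J}(B_j/\nu)^2$ tends to zero in probability when
$n\to\infty$ and then $J\to\infty$. This gives the assertion for the blocks.

By Proposition \ref{P1}, the cycles within the first $J$ blocks are those of independent uniform
permutations. Their scaled lengths converge to independent PD(1) divisions of $b_1,\dots,b_J$. The squared
lengths of all other cycles sum to at most $\sum_{j>J}B_j^2$. Letting $J\to\infty$ completes the proof. \qed

\subsubsection{Proof of Corollary \ref{C1}}
Classify $r$ distinct pieces according to which of them lie in a common block. By \eqref{PD}, those with labels
in $A$, lying in a block of size $b$, contribute the density $\chi_{\sum_{a\in A}x_a<b}/\prod_{a\in A}x_a$.
Summing over distinct blocks by means of \eqref{bmom} gives \eqref{rho}.

A block of size $b\in[x,2x]$ has a piece larger than $x$ with probability $\log(b/x)$, and for larger blocks this
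probability is at least $\log2$. The first moment bound and Bonferroni's inequality give
$$
\int_x^{2x}\cG_\lambda(v)\frac{dv}v-\cG_\lambda(x,x)\le\PP(Y_1(\lambda)>x)\le\int_x^\infty\cG_\lambda(v)\frac{dv}v .
$$
By \eqref{Had}, $\cG_\lambda(x,x)\le e^{-5x^3/4+O(x^2)}$. By \eqref{cG1},
$\cG_\lambda(v)\sim3(2\pi)^{-1/2}v^{-3/2}e^{-v(v-2\lambda)^2/8}$. Both integrals are thus asymptotic to the right
side of \eqref{tail}. \qed

\begin{remark}
1.~Without its rational factors, the integral in \eqref{cG} is, up to a change of scale, the Laplace
transform of the $m$-point correlation of the Airy point process, in the form given in \cite{BG16}. The
rational factors arise because $s_{(M)}$ displaces a single source in Section \ref{S2.2}. The critical
window of the walk thus corresponds to the transition of Baik, Ben Arous and P\'ech\'e \cite{BBP05}. A link
between such Laplace transforms and products of transpositions was found by Okounkov \cite{Ok00}.\\
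2.~The tail of the largest component of the random graph has the same exponential factor as \eqref{tail},
but with the power $x^{-3/2}$ \cite{Pi01}.\\
3.~By \eqref{tail}, $Y_1(\lambda)$ is unbounded, so $Y(\lambda)$ is not a constant multiple of PD(1). The
condition $\varepsilon^3n\to\infty$ in Proposition \ref{P4} therefore cannot be weakened.
\end{remark}

\subsection{The supercritical range}\label{S4.2}
We now assume that $0<\varepsilon\le\varepsilon_0$ and $\lambda=\varepsilon n^{1/3}\to\infty$. Constants may
depend on $\varepsilon_0$. The main point is that two large blocks are unlikely to coexist.

\begin{proposition}\label{PT}
With $k_*=\lceil\nu\rceil$, we have $G_n(k_*,k_*)\le C\lambda^2e^{-\lambda}$ for large $n$.
\end{proposition}

\begin{proof}
Write $k=k_*$, so that $M=n-2k$, and take $c=M+k/\lambda$ in \eqref{G}. The determinant has modulus at most
$2/k^2$, and each factor $(z_a+k-M)/(z_a-M)$ at most $1+\lambda$. For real $z\in[M,c]$ we have $z+k\le n$, whence
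$$
(\log f_k)'(z)=\sum_{j=1}^k\Big(t-\frac1{z+j}\Big)\le\frac{k\varepsilon}n .
$$
Thus $f_k(c)\le Cf_k(M)$. By \eqref{dom} and the inequality $n/\sqrt k\le k$, it follows that
$\int|f_k(c+iv)|\,dv\le Ckf_k(M)$. Hence $G_n(k,k)\le C\lambda^2Wf_k(M)^2$. Finally
$$
Wf_k(M)^2=e^{-tk^2}\prod_{j=1}^k\Big(1+\frac k{M+j}\Big)\le e^{-k^2(t-1/M)},
$$
and $k^2(t-1/M)=k^2\varepsilon/n-2k^3/(nM)\ge\lambda-C$.
\end{proof}

\subsubsection{Proof of Proposition \ref{P4}}
Bonferroni's inequalities, and the fact that $G_n(k,k)$ decreases in $k$, give
\begin{equation}\label{Bon}
\PP(B_1\ge k)=G_n(k)+o(1),\qquad\text{uniformly for }k\ge k_*.
\end{equation}
We have $\mu_k-k=nh(k/n)$, where $h(x)=1-e^{-(1+\varepsilon)x}-x$. Note that $h(0)=h(\zeta)=0$ and
$h'(0)=\varepsilon$, and that $-h''$ lies between positive constants on $[0,1]$. Consequently $\zeta$ and
$-h'(\zeta)=1-(1+\varepsilon)(1-\zeta)$ are both of exact order $\varepsilon$. Also $\zeta$ is bounded away from $1$.

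Let $k_0$ be the right side of \eqref{B2}, rounded up. For large $n$, $\varepsilon^{-2}\le k_0\le k_*$, and
$k_*=o(\varepsilon n)$. For $k_0\le k\le k_*$ we therefore have
$\varepsilon k/2\le\mu_k-k\le\varepsilon k$. It follows that
$$
I_k\ge\frac{\varepsilon^2k}{8(1+\varepsilon_0)}\ge6\log\lambda,\qquad nk^{-3/2}\le\lambda^3 .
$$
By \eqref{G1} and \eqref{bin}, $G_n(k)=1+O(\lambda^{-3})$ in this range. Hence $\PP(B_1\ge k_*)\to1$ by
\eqref{Bon}, and
$$
\PP(B_2\ge k_0)\le G_n(k_0)-\PP(B_1\ge k_0)\to0 .
$$
This is \eqref{B2}.

Next fix $v\in\mathbb R$ and take $k=\lceil\zeta n+v\sigma_n\rceil$. As $\sigma_n$ is of order
$\sqrt{n/\varepsilon}=o(\varepsilon n)$, we have $k\sim\zeta n$. The second term of \eqref{G1} is then at most
$Cnk^{-3/2}=O(\lambda^{-3/2})$. For the first term, ${\rm Var}\,X_k\sim n\zeta(1-\zeta)\to\infty$, and
expanding $h$ about $\zeta$ gives
$$
\mu_k-k=h'(\zeta)v\sigma_n+O(1/\varepsilon)=(-v+o(1))\sqrt{n\zeta(1-\zeta)}.
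$$
The central limit theorem and \eqref{Bon} show that $\PP(B_1\ge k)\to\Phi(-v)$, which is the normal limit.
In particular $B_1/(\zeta n)\to1$ and $B_2/(\zeta n)\to0$ in probability. The statements about the cycles
now follow from Proposition \ref{P1}. \qed

\appendix
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
Here we prove Proposition \ref{P5}. Let $\ell^2_\downarrow$ be the set of non-increasing, non-negative
sequences in $\ell^2$. Given $x\in\ell^2_\downarrow$ and $\tau>0$, join each pair $i\ne j$ independently with
probability $1-e^{-\tau x_ix_j}$. We use the Feller property of the multiplicative coalescent, due to Aldous
\cite{Al97}. It states that the ordered masses of the components of this graph lie in $\ell^2_\downarrow$,
and that their law depends continuously on $x\in\ell^2_\downarrow$.

Start the walk from permutations whose ordered cycle lengths, divided by $\nu$, converge in $\ell^2$ to $x$.
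Every $x\in\ell^2_\downarrow$ arises in this way, since fixed points contribute at most $n/\nu^2$ to the
squared norm. Run the walk for time $\tau/\nu^2$, which increases $\lambda$ by $\tau$, and let $U_n$ be the
resulting scaled cycle lengths. Let $U_n^m$ be the same quantity when we keep only the $m$ longest initial
cycles, and only the transpositions with both points in them. A transposition merges two cycles or splits
one at a uniform point, and the number of those kept is Poisson with bounded mean. So for fixed $m$, $U_n^m$
converges in law to the split--merge chain at time $\tau$, started from $(x_1,\dots,x_m)$. We claim that
\begin{equation}\label{A1}
\lim_{m\to\infty}\limsup_{n\to\infty}\PP(\|U_n-U_n^m\|_2>\eta)=0\qquad(\eta>0).
\end{equation}

Let $\Gamma$ be the multigraph whose vertices are the initial cycles and whose edges are the transpositions
applied. Let $\Gamma^m$ be its restriction to the first $m$ vertices. For a component $F$, write $|F|$ for its
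number of points divided by $\nu$. Let $T_n\ge T_n^m$ be the sums of $|F|^2$ over the components of $\Gamma$ and of
$\Gamma^m$. By the Feller property, they have the same finite limit law as $n\to\infty$ and then $m\to\infty$.
Since they are ordered, $D=T_n-T_n^m$ tends to zero in probability in this limit. For a component $F$ of
$\Gamma$, let $F'$ be a largest component of $\Gamma^m$ within it, or the empty set if there is none. Then
$T_n^m\le\sum_F|F||F'|$, so
\begin{equation}\label{A2}
\sum_F|F|\,(|F|-|F'|)\le D .
\end{equation}

Call an edge of $\Gamma$ bad if it is not in $\Gamma^m$ and is not a bridge. Deleting a bad edge changes neither
$\Gamma^m$ nor the components of $\Gamma$, and so does not change $D$. Its two points lie in a common component $F$,
with one of them outside $F'$. Each pair of points carries a Poisson number of edges with mean $\tau/\nu^2$. The Mecke
formula for Poisson processes and \eqref{A2} therefore give
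$$
\EE\big[\#\{\text{bad edges}\}\,\chi_{D\le\delta}\big]\le\tau\delta\qquad(\delta>0).
$$
Hence, in the same limit, the probability that a bad edge exists tends to zero.

Suppose there is none. Then each connected piece $H$ of $F\setminus F'$ is attached to the rest of $\Gamma$
by exactly one edge. Consider the permutation induced on the complement of $H$, obtained by erasing the points
of $H$ from their cycles. The attaching transposition inserts a cycle lying in $H$ into another cycle, and so
leaves the induced permutation unchanged. At all times at most one point is mapped into $H$ from outside, and at
most one out of $H$, so transpositions within $H$ leave it unchanged too. Transpositions outside $H$ act on it in
the usual way.

Erasing the pieces $H$ in turn, we find that the permutation induced on $F'$ is the one used to define $U_n^m$. The
entries of $U_n$ and $U_n^m$ coming from $F$ can thus be matched with total error at most $2(|F|-|F'|)$.
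Ordering two sequences does not increase their $\ell^2$ distance, so $\|U_n-U_n^m\|_2^2\le4D$ by \eqref{A2}.
This proves \eqref{A1}.

By \eqref{A1}, the laws of the split--merge chains started from $(x_1,\dots,x_m)$ form a Cauchy sequence in the
Prokhorov metric. Their limit $P_\tau(x,\cdot)$ is also the limit law of $U_n$, for every sequence of initial
states tending to $x$. The cycle lengths of $\pi_t$ form a Markov chain, and their law at any one value of $\lambda$
converges by Proposition \ref{P3}. Induction on the number of times, using Skorokhod's representation, gives
convergence of the finite dimensional distributions to those of the Markov process with kernels $P_\tau$.

Finally, let $\lambda_j\to\infty$. By Proposition \ref{P3} we can choose $n_j$ so large that
$\lambda_jn_j^{-1/3}\to0$, and that the scaled cycle lengths for $(n_j,\lambda_j)$ are within Prokhorov distance
$1/j$ of $Y(\lambda_j)$. Along this sequence $\zeta n_j\sim2\lambda_jn_j^{2/3}$. Proposition \ref{P4} then shows
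that $Y(\lambda_j)/(2\lambda_j)$ converges to PD(1). \qed

\end{document}
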